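\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Occ}{\mathsf{Occ}}
\newcommand{\query}{\mathsf{query}}
\newcommand{\dfc}{\mathrm{def}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\title{A Near-Linear Cell-Probe Lower Bound\\ for Sampling $\AC$ Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

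\begin{document}
\maketitle

\begin{abstract}
A cell-probe sampler produces each of its $N$ output bits by adaptively reading $t$ cells of a uniformly random memory. Polynomial lower bounds on $t$ are known only for distributions that are also hard for $\AC$ circuits. For distributions that $\AC$ can sample, the best lower bounds have been at most logarithmic. We close this exponential gap, with three results.
\begin{itemize}
\item There is an explicit distribution, sampled exactly by a polynomial-size circuit of depth four, that requires $N/\log^{O(1)}N$ adaptive probes to words of $O(\log N)$ bits. This is optimal up to the power of the logarithm. With $t$ probes, the statistical distance is at least $1-2\cdot2^{-N/(t\log^{O(1)}N)}$.
\item For every $\gamma>0$, there is a distribution sampled by polynomial-size DNFs that requires $N^{1-\gamma}$ probes.
\item A partial match data structure for $n$ points in dimension $\omega(\log n)\le d\le n^{o(1)}$, with redundancy $r$ and query time $t$, satisfies $(r+1)t\ge n^{1-o(1)}$.
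\end{itemize}
The proofs build on the publish-and-overlap argument that Chakraborty, Engels, Jo and Liu used for interval graphs. The main new tool is a read-$k$ type inequality for adaptive decision trees that does not depend on their depth.
\end{abstract}

\section{Introduction}

The complexity of distributions~\cite{Vio12} asks how hard it is to \emph{generate} a given distribution from uniform randomness. Two of its central models are $\AC$ circuits and \emph{cell-probe samplers}, also called decision forests. The second model is closely tied to succinct data structures. If a data structure has $r$ bits of redundancy, then running its query algorithm on a random memory gives a sampler whose statistical distance from the target is at most $1-2^{-r}$.

Lovett and Viola~\cite{LV12} and Beck, Impagliazzo and Lovett~\cite{BIL12} showed that a random codeword of a good code is hard to sample in both models. The reason is the same in both: a small change to the input usually changes few outputs. Such an argument cannot tell the models apart.

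Viola~\cite{Vio23} gave the first lower bound aimed specifically at adaptive cell probes, and used it to separate them from $\AC$. His method loses a factor of $w^{O(t)}$ for $t$ probes to $w$-bit words, so the separation is at most logarithmic. Alekseev, G\"o\"os, Myasnikov, Riazanov and Sokolov~\cite{AGMRS25} proved that a random permutation, which is easy for $\AC$, needs $(\log n)^{1/2-\varepsilon}$ adaptive probes. As they note, $O(\log^2n)$ probes suffice for it. Larger gaps are known against \emph{non-adaptive} samplers~\cite{AGMRS25}, up to a near-linear one by Byramji, Kane, Morris and Ostuni~\cite{BKMO26}, whose hard distribution takes only two adaptive probes.

To our knowledge, nothing so far has ruled out that every $\AC$ distribution has a sampler making polylogarithmically many adaptive probes. In this paper we ask: \emph{how many adaptive cell probes does it take to simulate an $\AC$ sampler?} The answer is that, up to polylogarithmic factors, nothing beats reading all the randomness.

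\subsection{Our Set-up}

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. A \emph{memory} $M$ consists of $s$ cells over an alphabet of size $W=2^w\ge2$. A \emph{decision tree} probes cells adaptively, never the same cell twice, and outputs a bit. It \emph{accepts} if the bit is $1$. A \emph{forest} $f$ of depth $t\ge1$ has one tree $f_z$ of depth at most $t$ for each output position $z$. We call $z$ a \emph{query}. The forest samples the distribution $f(U)$, where $U$ is a uniform memory. The number of cells of a sampler is unrestricted. Statistical distance is denoted by $\Delta$.

All our hard instances are Bloom filters whose hash functions have limited independence.

\begin{definition}\label{def:family}
Functions $h_1,\dots,h_D\colon\{0,1\}^d\to[q]$ form a \emph{$(k,\Gamma)$-family} if, for a uniform \emph{item} $p\in\{0,1\}^d$, each $h_j(p)$ is uniform and
\[
\Pr[h_{j_1}(p)=v_1,\dots,h_{j_k}(p)=v_k]\le\Gamma q^{-k}
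\]
for all distinct $j_1,\dots,j_k$ and all $v_1,\dots,v_k$. The \emph{occupancy table} $\Occ(X)$ of a list of items $X=(X_1,\dots,X_n)$ has one bit for each query $(j,v)\in[D]\times[q]$. This bit is $1$ if and only if $h_j(X_a)=v$ for some $a\in[n]$.
\end{definition}

The table has $N=Dq$ bits. Each bit is an OR of $n$ tests on $d$ input bits, which is why circuits sample it easily.

\subsection{Our Contribution}

\begin{theorem}\label{thm:ac}
There are a constant $c>0$ and, for infinitely many $N$, an explicit distribution $\cD$ on $\{0,1\}^N$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item A circuit of depth four and size $N^{O(1)}$ samples $\cD$ exactly from at most $N$ uniform bits.
\item Every forest $f$ of depth $t$ with word size $w$ satisfies
\[
\Delta(f(U),\cD)\ge1-2\cdot2^{-cN/(tw\log^{30}N)}.
\]
\end{enumerate}
\end{theorem}

Thus even distance $0.99$ requires $t=\Omega(N/(w\log^{30}N))$, whereas $\lceil N/w\rceil$ probes read the circuit's whole input. We have not tried to optimize the exponent $30$. Almost the same separation holds at depth two.

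\begin{theorem}\label{thm:dnf}
For every $\gamma>0$ and infinitely many $N$, there is an explicit distribution $\cD$ on $\{0,1\}^N$ with the following properties. It is sampled exactly by DNFs of size $N^{O_\gamma(1)}$ and width $O_\gamma(\log N)$, one for each output bit. Every forest $f$ of depth $t$ with word size $w$ satisfies
$\Delta(f(U),\cD)\ge1-2\cdot2^{-N^{1-\gamma}/(tw)}$.
\end{theorem}

The same argument applies to succinct data structures. In the \emph{partial match} problem~\cite{Riv76}, one stores a set of $n$ points of $\{0,1\}^d$. A query is a pattern in $\{0,1,*\}^d$, and asks whether some stored point matches it.

\begin{theorem}\label{thm:pm}
Let $d=\omega(\log n)$ and $d,w=n^{o(1)}$. A deterministic partial match data structure that uses $\log\binom{2^d}{n}+r$ bits and answers queries with $t$ probes satisfies
\[
(r+1)\,t\ge n^{1-o(1)}.
\]
\end{theorem}

So with redundancy $n^{o(1)}$, a linear scan is essentially optimal, however the points are encoded. Earlier cell-probe lower bounds for partial match~\cite{MNSW98,Pat11} allow far more space but do not exceed $O(d)$ probes. Theorem~\ref{thm:pm} says nothing when $r\ge n$.

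\subsection{Previous techniques}

\emph{Distance arguments.} G\'al and Miltersen~\cite{GM07} proved trade-offs of the form $rt=\Omega(n)$ for problems whose answer vectors form a good code. This is the data structure counterpart of the sampling bounds for codes. It does not apply here, because replacing one item changes at most $2D$ bits of an occupancy table.

\emph{Round elimination.} P\v{a}tra\c{s}cu and Viola~\cite{PV10} \emph{publish} the cells probed by a batch of queries, so that those cells become free to read. They show that other queries overlap the published cells, and hence save a probe. Liu and Yu~\cite{LY20} extended this to hard queries that depend on the database. Chakraborty, Engels, Jo and Liu~\cite{CEJL23} let the published batch depend on the database too. They work with \emph{tuples} of queries that jointly verify one stored object, and force an overlap by a mutual information argument. Their approach is our starting point. Publishing a random sample in order to remove correlations is also known as \emph{pinning}~\cite{Mon08,RT12}.

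\emph{Concentration.} If each variable is read by few of a family of non-adaptive tests, then the tests obey a Chernoff-type bound, by Shearer's inequality~\cite{GLSS15}. The corresponding bounds for decision forests~\cite{BIL12} weaken with the depth. Our Lemma~\ref{lem:spread} does not. Its proof combines two known devices: revealing variables in random order, as in Radhakrishnan's entropy method~\cite{Rad97}, and the martingale behind the level-one inequalities for decision trees~\cite{OS07,SS10}. We also use the minimax and rounding argument for stable committees of Jiang, Munagala and Wang~\cite{JMW20}, which we reprove in the form we need.

\section{Technical Overview}

For an item $p$, define the tuple of hard queries
\[
\query(p)=\bigl((1,h_1(p)),\dots,(D,h_D(p))\bigr).
\]
If $p$ is stored, then all of these queries accept. As in~\cite{CEJL23}, the tuples that matter are chosen by the database, and the queries in a tuple verify the same object.

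\subsection{The Issue of Applying Chakraborty et al.'s Technique}

In~\cite{CEJL23}, an overlap is a form of progress. It saves one probe, at the price of multiplying the number of published bits by $\log^{O(1)}n$. This can be repeated only $O(\log n/\log\log n)$ times.

We make the overlap a \emph{contradiction}, so that nothing has to be repeated. Two facts are in conflict.
\begin{enumerate}[label=(\arabic*)]
\item A random query accepts with probability at most $1/8$. Yet all $D$ queries of $\query(p)$ accept with probability at least about $2^{-d}$, and we choose $D\gg d$. So these queries are strongly correlated, and they must share cells.
\item Any $k$ queries of $\query(p)$ look independent when $p$ is random. So they can share a cell only if a noticeable fraction of \emph{all} queries probe it. Publishing the probes of $\log^{O(1)}n$ random queries removes all such cells.
\end{enumerate}
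If the sampler is only required to overlap the target in probability mass $2^{-r}$, we publish $O(r)$ batches and argue about a typical one. In total, $rtw\log^{O(1)}n$ bits are published. If this is much less than $n$, a stored item still looks random, and (1) contradicts (2).

\subsection{Towards a Near-Linear Bound}

The difficulty is to prove (1) in a form strong enough for (2). Once $t>\sqrt n$, two queries may share cells by accident. We therefore need a cell that is shared by $k\approx\log n$ queries, and a proof that this happens which is insensitive to $t$. It has two ingredients.

\paragraph{Spread acceptance is rare.} Consider a family of trees, each of which accepts with small probability. Lemma~\ref{lem:spread} says that very few memories have a large accepting subfamily in which every cell is probed by only a small fraction of the trees. The subfamily may depend on the memory in an arbitrary way.

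\paragraph{Cutting the probe sequences.} Suppose that all of $\query(p)$ accepts. If the probe sequences are spread out, Lemma~\ref{lem:spread} applies directly. Otherwise we cut them just before a small set of meeting points, chosen so that the remaining prefixes are spread out. The queries then fall into many groups of size $k$, each about to probe a common cell. By (2), such a meeting is very unlikely on a random memory. So Lemma~\ref{lem:spread} applies again, this time to trees that test for a meeting.

\section{Preliminaries}

For a random variable $Y$ on a finite set $\Omega$, its \emph{deficiency} is $\dfc(Y)=\log|\Omega|-H(Y)$. This is its Kullback--Leibler divergence from the uniform distribution. We use the following standard facts.

\begin{proposition}\label{prop:info}
Let $\mathsf P,\mathsf Q$ be distributions on a finite set.
\begin{enumerate}[label=(\roman*)]
\item $\Delta(\mathsf P,\mathsf Q)\le\sqrt{\KL(\mathsf P\|\mathsf Q)}$.
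\item If $\mathsf P(A)=1$, then $\KL(\mathsf P\|\mathsf Q)\ge\log(1/\mathsf Q(A))$.
\item With divergence measured in nats, $\E_{\mathsf P}\,\psi\le\KL(\mathsf P\|\mathsf Q)+\ln\E_{\mathsf Q}\,e^{\psi}$ for every real function $\psi$.
\item If $X=(X_1,\dots,X_n)$ takes values in $\Omega^n$, and $a\in[n]$ is uniform and independent of $X$, then $\dfc(X_a)\le\dfc(X)/n$.
\end{enumerate}
\end{proposition}

\paragraph{Terminology for published cells.}
Let $M$ be a random memory, not necessarily uniform. A \emph{state} $\Pi$ is a random variable that specifies a set of published cells and their contents in $M$, and possibly other information. A \emph{uniform completion} of a state agrees with it on the published cells, and is independent and uniform on the others. The \emph{potential} of $\Pi$ is
\[
\Phi(\Pi)=w\cdot\E[\text{number of unpublished cells}]-H(M\mid\Pi)\ \ge0 .
\]
The empty state has potential $\dfc(M)$.

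\begin{proposition}\label{prop:potential}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Adding a random variable $Z$ to the state, without publishing any cell, raises the potential by $I(M;Z\mid\Pi)$.
\item Suppose that we run some trees determined by $\Pi$ on $M$, and publish all cells they probe. The potential drops by $\E\,\KL(\mathsf P_\Pi\|\mathsf Q_\Pi)$. Here $\mathsf P_\Pi$ is the conditional law of the transcript given $\Pi$, and $\mathsf Q_\Pi$ is its law on a uniform completion of $\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is the definition of mutual information. For (ii), a transcript $\tau$ with $m$ new cells has $\mathsf Q_\Pi(\tau)=2^{-wm}$. So the expected divergence is $w\,\E m-H(\tau\mid\Pi)$. Since $\tau$ is a function of $(M,\Pi)$, the conditional entropy of $M$ drops by exactly $H(\tau\mid\Pi)$.
\end{proof}

Throughout the paper, $\Lambda=\log(2s)$. Note that $\Lambda\ge\sum_{m=1}^s1/m$.

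\section{The Lower Bound}

All three theorems follow from one trade-off.

\begin{theorem}\label{thm:main}
Let $h_1,\dots,h_D\colon\{0,1\}^d\to[q]$ be a $(k,\Gamma)$-family with
\[
k\ge2,\qquad q\ge2^{12}n,\qquad D\ge10^5k^2d\Lambda .
\]
Let $f$ be a forest of depth $t\le s$ on $s$ cells. Suppose that $X\in(\{0,1\}^d)^n$ and a memory $M$ are jointly distributed so that $f(M)=\Occ(X)$ always, and $\dfc(X),\dfc(M)\le r$ for some $r\ge1$. Then
\[
r\,t\,w\cdot D^5\,(\Gamma s^2)^{1/(k-1)}=\Omega(n),
\]
with an absolute constant.
\end{theorem}

The key step is the following lemma, which is fact (1) of the overview. For trees $T_1,\dots,T_D$ running on a common uniform memory, define their \emph{$k$-wise overlap}
\[
\Xi=\sum_{(j_1,\dots,j_k)}\ \sum_{c\in[s]}\Pr[T_{j_1},\dots,T_{j_k}\text{ all probe }c],
\]
where the outer sum is over ordered tuples of distinct indices.

\begin{lemma}[Large Overlap]\label{lem:overlap}
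Let $k\ge2$ and $g\ge1$ be integers with $D\ge8kg$. Suppose that $T_1,\dots,T_D$ accept a uniform memory with average probability at most $1/8$. Then either $\Xi>1/(2sD^k)$, or
\[
\Pr[T_1,\dots,T_D\text{ all accept}]\le2^{\,1-g/(768k\Lambda)}.
\]
\end{lemma}

We first prove the theorem assuming the lemma, whose proof is in Section~\ref{sec:overlap}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[
g=\lceil4608\,kd\Lambda\rceil,\qquad
B=\bigl\lceil kD^4(512\,\Gamma st)^{1/(k-1)}\bigr\rceil,\qquad
L=\lceil2^{25}r\rceil,\qquad
\lambda=2^{-25}/d .
\]
Then $D\ge8kg$ and $k,d\le D\le B$. It suffices to refute
\begin{equation}\label{eq:assume}
r+L\,(Btw+d+Dtw)\le n/64,
\end{equation}
because its left side is $O(rtwB)$ and $B=O(D^5(\Gamma s^2)^{1/(k-1)})$. Assume that \eqref{eq:assume} holds.

Start with the empty state, and perform $L$ rounds of the following two steps with fresh randomness.
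\begin{enumerate}
\item Draw $B$ independent uniform queries and add them to the state. Run them on $M$ and publish the cells they probe.
\item Draw a uniform $a\in[n]$ and let $P=X_a$. Toss a coin with heads probability $\lambda$ and add its outcome to the state. On heads, add $P$ to the state, run $\query(P)$ on $M$, and publish the cells probed.
\end{enumerate}

Let $A_\ell$ be the drop in potential caused by publishing in Step 1 of round $\ell$. Let $C_\ell$ be the drop caused by publishing in Step 2, conditioned on heads in that round. By Proposition~\ref{prop:potential}, both are expected divergences, so they are nonnegative. The potential starts at no more than $r$. It rises only when an item is added, and so by at most $\lambda d$ per round. Therefore
\[
\sum_{\ell=1}^L(A_\ell+\lambda C_\ell)\le r+L\lambda d\le2L\lambda d .
\]
Fix a round $\ell$ with $A_\ell+\lambda C_\ell\le2\lambda d$. In this round,
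\begin{equation}\label{eq:round}
A_\ell\le2^{-24}\qquad\text{and}\qquad C_\ell\le2d .
\end{equation}
Let $\Pi^-$ and $\Pi$ be the states before and after its Step 1, and let $P$ be the item drawn in its Step 2.

For a memory $M'$, let $\load_c(M')$ be the fraction of queries that probe cell $c$ on $M'$. Thus $\sum_c\load_c(M')\le t$. For a state $\pi$, a uniform completion $M'$ of $\pi$, and a uniform query $z$, define
\[
\acc(\pi)=\Pr[f_z(M')=1],\qquad
\ov(\pi)=\E\sum_{c\text{ unpublished}}\load_c(M')^k .
\]
Call $\pi$ \emph{good} if $\acc(\pi)\le2^{-7}$ and $\ov(\pi)\le16\,t\,(k/B)^{k-1}$.

\begin{claim}\label{cl:state}
The state $\Pi$ is good with probability at least $3/4$.
\end{claim}

\begin{proof}
Let $\widetilde\Pi$ be obtained from $\Pi^-$ by performing Step 1 on a uniform completion $M'$ of $\Pi^-$, in place of $M$. The divergence of $\Pi$ from $\widetilde\Pi$ is $A_\ell$, so $\Delta(\Pi,\widetilde\Pi)\le2^{-12}$. Given $\widetilde\Pi$, the memory $M'$ is a uniform completion of $\widetilde\Pi$.

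Let $z_1$ be the first of the $B$ queries. Its answer can be read from the resulting state. On $M$ it accepts with probability at most $n/q\le2^{-12}$, since $\Occ(X)$ has at most $Dn$ ones. Hence
\[
\E\,\acc(\widetilde\Pi)=\Pr[f_{z_1}(M')=1]\le2^{-11}.
\]
Given $M'$, a cell $c$ escapes all $B$ queries with probability $(1-\load_c(M'))^B$. Hence
\[
\E\,\ov(\widetilde\Pi)\le\E\sum_c\load_c(M')^k\,e^{-B\,\load_c(M')}
\le t\max_{x\ge0}x^{k-1}e^{-Bx}\le t\,(k/B)^{k-1}.
\]
By Markov's inequality, each condition for being good fails for $\widetilde\Pi$ with probability at most $1/16$. So $\Pi$ fails to be good with probability at most $1/8+2^{-12}$.
\end{proof}

Call an item $p$ \emph{unlikely} for $\pi$ if, on a uniform completion of $\pi$, the probability that all of $\query(p)$ accepts is at most $2^{-5d}$.

\begin{claim}\label{cl:item}
If $\pi$ is good, then at least $7/8$ of all items are unlikely for $\pi$.
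\end{claim}

\begin{proof}
Hard-wire the published cells into the trees, so that they probe only unpublished cells. Let $p$ be uniform, and consider the $D$ trees of $\query(p)$. Each $h_j(p)$ is uniform, so their average acceptance probability has expectation $\acc(\pi)\le2^{-7}$. It exceeds $1/8$ for at most $1/16$ of the items.

Let $\Xi(p)$ be the $k$-wise overlap of these trees. Fix a completion $M'$ and an unpublished cell $c$. Let $x_j$ be the fraction of $v\in[q]$ for which query $(j,v)$ probes $c$, so that $\sum_jx_j=D\,\load_c(M')$. By Definition~\ref{def:family}, for distinct $j_1,\dots,j_k$, the corresponding queries of $\query(p)$ all probe $c$ with probability at most $\Gamma x_{j_1}\cdots x_{j_k}$. Summing over tuples and cells, and averaging over $M'$, gives
\[
\E_p\,\Xi(p)\le\Gamma D^k\,\ov(\pi).
\]
So, for all but $1/16$ of the items,
\[
\Xi(p)\le256\,\Gamma D^kt\,(k/B)^{k-1}\le\frac1{2sD^k}.
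\]
The last step uses the choice of $B$ and $4(k-1)\ge2k$. For an item that satisfies both conditions, Lemma~\ref{lem:overlap} bounds the probability that all its queries accept by $2^{1-6d}\le2^{-5d}$.
\end{proof}

\begin{claim}\label{cl:uniform}
The pair $(\Pi,P)$ is within distance $1/8$ of $(\Pi,p)$, where $p$ is an independent uniform item.
\end{claim}

\begin{proof}
The coins and the queries of Step 1 are independent of $X$ and of the past. The rest of what a round adds to the state has conditional entropy at most $Btw+d+Dtw$. By \eqref{eq:assume}, the expected deficiency of $X$ given $\Pi$ is therefore
\[
\dfc(X)+I(X;\Pi)\le n/64 .
\]
By Proposition~\ref{prop:info}(iv), the expected deficiency of $P$ given $\Pi$ is at most $1/64$. Now apply Proposition~\ref{prop:info}(i).
\end{proof}

By the three claims, $P$ is unlikely for $\Pi$ with probability at least $1-\frac14-\frac18-\frac18=\frac12$. On the true memory $M$, however, all of $\query(P)$ always accepts. By Proposition~\ref{prop:info}(ii), the divergence in Step 2 is at least $5d$ whenever $P$ is unlikely for $\Pi$. The coin is independent of $(\Pi,P,M)$, so $C_\ell\ge5d/2$. This contradicts \eqref{eq:round}.
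\end{proof}

\subsection{Proving the Large Overlap}\label{sec:overlap}

We need two lemmas. The first is the depth-free inequality, proved in Section~\ref{sec:mutual}. Families of trees are indexed, and may contain repetitions.

\begin{lemma}[Spread Acceptance]\label{lem:spread}
Let $\cT$ be a finite family of trees on $s$ cells that accept a uniform memory with average probability $\alpha$. Let $\beta,\eta>0$. Let $G$ be a set of memories such that each $M\in G$ has a subfamily $\cT_M\subseteq\cT$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $|\cT_M|\ge\beta|\cT|$, and every tree of $\cT_M$ accepts $M$;
\item on $M$, each cell is probed by at most $\eta|\cT_M|$ trees of $\cT_M$.
\end{enumerate}
Then $\Pr[U\in G]\le(\alpha/\beta^2)^{1/(48\eta\Lambda)}$.
\end{lemma}

The second lemma is an instance of the stable committee argument of~\cite{JMW20}. A \emph{path} is a sequence of distinct cells.

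\begin{lemma}[Cutting]\label{lem:cut}
For any $D$ paths and any integer $g\ge1$, one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item There are at least $D/2$ paths such that each cell lies on at most $2D/g$ of them.
\item There are a set $K$ of at most $g$ cells and at least $D/4$ paths that meet $K$, with the following property. If these paths are cut just before their first cell in $K$, then each cell lies on at most $2D/g$ of the resulting prefixes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pos_j(K)$ be the first position on path $j$ that holds a cell of $K$, or $\infty$ if there is none. Write $\pos_j(c)$ for $\pos_j(\{c\})$.

Consider the zero-sum game in which one player picks a set $K$ of at most $g$ cells, and the other picks a cell $c$ and gains $|\{j:\pos_j(c)<\pos_j(K)\}|$. Against any distribution of $c$, the first player can let $K$ consist of $g$ independent samples from that distribution. On each path, at most one of the $g+1$ samples is strictly earliest, so the expected gain is at most $D/(g+1)$. By the minimax theorem, there is a random set $K$ such that
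\begin{equation}\label{eq:lottery}
\sum_{j=1}^D\Pr[\pos_j(c)<\pos_j(K)]\le D/g\qquad\text{for every cell }c .
\end{equation}

Let $y_j$ be the least $y\in\{1,2,\dots\}\cup\{\infty\}$ with $\Pr[\pos_j(K)\le y]\ge1/2$. If $\pos_j(c)<y_j$, then the $j$-th term of \eqref{eq:lottery} exceeds $1/2$. So each cell $c$ satisfies $\pos_j(c)<y_j$ for at most $2D/g$ indices $j$.

If $y_j=\infty$ for at least $D/2$ paths, these paths give (a). Otherwise more than $D/2$ of the $y_j$ are finite. Then some outcome of $K$ has $\pos_j(K)\le y_j<\infty$ for at least $D/4$ paths, which gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Assume that $\Xi\le1/(2sD^k)$. For each memory on which all the trees accept, apply Lemma~\ref{lem:cut} to their $D$ probe sequences. Let $G_a$ and $G_b$ be the sets of such memories on which (a) and (b) hold, respectively.

For $G_a$, apply Lemma~\ref{lem:spread} to the family $T_1,\dots,T_D$, with $\alpha\le1/8$, $\beta=1/2$ and $\eta=4/g$. This gives
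\[
\Pr[U\in G_a]\le2^{-g/(192\Lambda)}.
\]

For $G_b$, we define a new family $\cT$. It has one tree for each ordered tuple $(j_1,\dots,j_k)$ of distinct indices and each cell $c$. This tree simulates $T_{j_1},\dots,T_{j_k}$ in turn, each until it is about to probe $c$ or it halts, and reuses any value it has already read. It accepts if all $k$ simulations reach a probe of $c$. Thus $|\cT|\le sD^k$, and the average acceptance probability is $\alpha=\Xi/|\cT|$.

Fix $M\in G_b$. Classify the paths given by (b) according to their first cell in $K$. Split each class into groups of size $k$, discarding fewer than $k$ paths per class. At most $gk\le D/8$ paths are discarded, so at least $D/(8k)$ disjoint groups remain.

Each group, in increasing order of indices and together with its cell of $K$, specifies a tree of $\cT$. This tree accepts $M$ and probes only cells of the group's prefixes. Let $\cT_M$ consist of these trees. The fraction of them that probe any given cell is at most
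\[
\eta=\frac{2D/g}{D/(8k)}=\frac{16k}g .
\]
We can take $\beta=1/|\cT|$, and then $\alpha/\beta^2=\Xi\,|\cT|\le1/2$. Lemma~\ref{lem:spread} gives
\[
\Pr[U\in G_b]\le2^{-g/(768k\Lambda)}.
\]
Adding the two bounds proves the lemma.
\end{proof}

\subsection{Analysis of the Mutual Information}\label{sec:mutual}

We now prove Lemma~\ref{lem:spread}. All information quantities in this subsection are in nats.

We may assume that $G$ is nonempty. Let $M$ be uniform on $G$, so that its deficiency is $\kappa=\ln(1/\Pr[U\in G])$. Given $M$, let $J$ be uniform in $\cT_M$. Let $Y$ consist of $J$ and its transcript on $M$, and let $S$ be the set of cells that $J$ probes. Property (ii) says that
\begin{equation}\label{eq:load}
\Pr[c\in S\mid M]\le\eta\qquad\text{for every cell }c .
\end{equation}

The plan is to reveal the cells of $M$ in an independent, uniformly random order, and to track how surprising $Y$ is. Before anything is revealed, $Y$ is surprising because it always accepts. At the end, only the choice of $J$ is surprising. We show that each step removes little of the surprise.

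Let $\rho$ describe the cells revealed so far and their contents, and let $V$ be the set of the remaining cells. Let $\mathsf Q_\rho$ be the law of a uniform tree of $\cT$ together with its transcript on a uniform completion of $\rho$. Define
\begin{equation}\label{eq:psi}
\Psi(\rho)=\KL\bigl((Y\mid\rho)\,\|\,\mathsf Q_\rho\bigr)
=\ln|\cT|+\ln W\cdot\E\bigl[|S\cap V|\bigm|\rho\bigr]-H(Y\mid\rho),
\end{equation}
where $\rho$ is regarded as fixed. Let $\Psi_m$ be the expectation of $\Psi(\rho)$ at the time when $|V|=m$. By Proposition~\ref{prop:info}(ii) and property (i),
\begin{equation}\label{eq:ends}
\Psi_s\ge\ln(1/\alpha),\qquad
\Psi_0=\E\ln\frac{|\cT|}{|\cT_M|}\le\ln(1/\beta).
\end{equation}
For $c\in V$, let $\delta_c$ be the deficiency of $M_c$ given $\rho$. Put $\theta=2\Lambda\ge2$.

\begin{claim}\label{cl:step}
For every $\rho$,
\[
\sum_{c\in V}\bigl(\Psi(\rho)-\E[\Psi(\rho,c,M_c)\mid\rho]\bigr)
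\le\frac{\Psi(\rho)}\theta+12\,\theta\eta\sum_{c\in V}\delta_c .
\]
\end{claim}

\begin{proof}
We condition on $\rho$ throughout. Let $x_c(v)=W\Pr[M_c=v]$, and let $\E_u$ denote expectation over a uniform symbol $v$. Then $\E_ux_c=1$ and $\delta_c=\E_u\varphi(x_c)$, where $\varphi(x)=x\ln x-x+1\ge0$.

By \eqref{eq:psi}, the term of cell $c$ on the left side is $\ln W\cdot\Pr[c\in S]-I(Y;M_c)$. The mutual information is the expected divergence of $(M_c\mid Y)$ from $M_c$. When $c\in S$, the former is a point mass. Dropping the other, nonnegative, terms gives
\[
I(Y;M_c)\ge\E\Bigl[\one_{c\in S}\ln\frac{W}{x_c(M_c)}\Bigr].
\]
So the left side of the claim is at most
\begin{equation}\label{eq:sum}
\E\sum_{c\in S\cap V}\ln x_c(M_c).
\end{equation}
Let $b_c=\min\{x_c-1,\,1/\theta\}$. Then
\[
\ln x_c\le b_c+\one_{x_c>1+1/\theta}\ln x_c ,
\]
and we bound the contributions of the two parts to \eqref{eq:sum} separately.

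\emph{Large values.} Let $x\ge1+1/\theta$ and $y=\ln x$, so that $y\ge1/(2\theta)$. Since $1-e^{-z}\ge z/2$ for $0\le z\le1$,
\[
\frac{\varphi(x)}{x\ln x}=\int_0^1(1-e^{-\xi y})\,d\xi
\ge\int_0^1\bigl(1-e^{-\xi/(2\theta)}\bigr)\,d\xi\ge\frac1{8\theta}.
\]
By \eqref{eq:load}, $\Pr[c\in S\mid M_c]\le\eta$. Hence the second part contributes, for each cell $c$, at most
\[
\eta\,\E_u\bigl[\one_{x_c>1+1/\theta}\,x_c\ln x_c\bigr]\le8\theta\eta\,\delta_c .
\]

\emph{Small values.} We have $\E_ub_c\le\E_u(x_c-1)=0$. We also have $b_c^2\le4\varphi(x_c)$. For $x_c\le2$ this holds because $\varphi''\ge1/2$ on $(0,2]$, and for $x_c>2$ it holds because $4\varphi(2)>1$. Since $e^z\le1+z+z^2$ for $z\le1$, and $\theta b_c\le1$,
\[
\sigma_c:=\ln\E_ue^{\theta b_c}\le4\theta^2\delta_c .
\]
Under $\mathsf Q_\rho$, every probed cell of $V$ is uniform and independent of the earlier probes. So the function
\[
\psi(Y)=\sum_{c\in S\cap V}\bigl(\theta\,b_c(M_c)-\sigma_c\bigr)
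\]
satisfies $\E_{\mathsf Q_\rho}e^\psi=1$, by induction along the tree. Proposition~\ref{prop:info}(iii) gives $\E\,\psi(Y)\le\Psi(\rho)$. Using \eqref{eq:load} once more,
\[
\E\sum_{c\in S\cap V}b_c(M_c)
\le\frac{\Psi(\rho)}\theta+4\theta\sum_{c\in V}\Pr[c\in S]\,\delta_c
\le\frac{\Psi(\rho)}\theta+4\theta\eta\sum_{c\in V}\delta_c .
\]
Adding the two contributions proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Let $\kappa_m$ be the expectation of $\frac1m\sum_{c\in V}\delta_c$ at the time when $|V|=m$. The next cell to be revealed is uniform in $V$ and independent of $(M,J)$. So the chain rule gives $\sum_{m=1}^s\kappa_m=\kappa$, and Claim~\ref{cl:step} gives
\[
\Bigl(1-\frac1{\theta m}\Bigr)\Psi_m\le\Psi_{m-1}+12\,\theta\eta\,\kappa_m .
\]
We have $\prod_{m=1}^s(1-\frac1{\theta m})\ge1-\Lambda/\theta=\frac12$. Unrolling the recurrence therefore yields
\[
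\Psi_s\le2\Psi_0+24\,\theta\eta\kappa=2\Psi_0+48\,\eta\Lambda\kappa .
\]
By \eqref{eq:ends}, $48\eta\Lambda\kappa\ge\ln(\beta^2/\alpha)$, which is the required bound.
\end{proof}

\section{Hard Distributions and Partial Match}

It remains to choose hash families. For sampling we use Reed--Solomon codewords, as in the superimposed codes of Kautz and Singleton~\cite{KS64}.

Let $b$ be a large integer, and let $2\le k\le b$. Set
\[
q=2^b,\qquad n=2^{b-12},\qquad d=kb,\qquad D=10^6k^3b^2,\qquad N=Dq .
\]
For large $b$ we have $D\le q$. An item is the coefficient vector of a polynomial $p$ of degree less than $k$ over $\mathbb F_q$. Let $h_j(p)$ be the value of $p$ at the $j$-th field element. By interpolation, this is a $(k,1)$-family. Let $\cD_{b,k}$ be the law of $\Occ(X)$ for uniform $X$. It is generated from $nd\le N$ random bits.

\begin{lemma}\label{lem:sampling}
Let $f$ be a forest of depth $t$, and let $\varepsilon=1-\Delta(f(U),\cD_{b,k})>0$. Then
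\[
\log(2/\varepsilon)\cdot tw=\Omega\bigl(N^{1-8/(k-1)}/D^6\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $t\le N$. By Lemma~\ref{lem:hash} in Appendix~\ref{sec:hash}, we may replace $f$ with a forest on $s=N^4$ cells whose output law $\mu$ satisfies
\[
\varepsilon':=\sum_y\min\{\mu(y),\cD_{b,k}(y)\}\ge\varepsilon/2 .
\]
Draw a table $y$ with probability $\min\{\mu(y),\cD_{b,k}(y)\}/\varepsilon'$. Then draw $M$ uniformly from $f^{-1}(y)$, and $X$ uniformly from $\Occ^{-1}(y)$. We always have $f(M)=\Occ(X)$. Each of $M$ and $X$ has density at most $1/\varepsilon'$ with respect to the uniform distribution. So their deficiencies are at most $r=\log(2/\varepsilon)\ge1$.

Since $N\le q^2$, we have $\Lambda\le9b$, and hence $D\ge10^5k^2d\Lambda$. Apply Theorem~\ref{thm:main} with $\Gamma=1$ and $n=2^{-12}N/D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
Take $k=b$. Then $N^{8/(k-1)}=O(1)$ and $D^6=O(\log^{30}N)$, so Lemma~\ref{lem:sampling} gives (ii).

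For (i), note that $h_j$ is linear over $\mathbb F_2$. The test $h_j(X_a)=v$ is thus an AND of $b$ parity conditions, each on at most $b^2$ input bits. Split each parity into $b$ blocks of at most $b$ bits. Write the condition as a CNF in the block parities, and write each block parity and its negation as a DNF. Merging the two adjacent OR layers gives an AND--OR--AND circuit of size $2^{O(b)}$ for the test. An OR over $a\in[n]$ gives the output bit, at depth four.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
Take a constant $k$ with $8/(k-1)\le\gamma/2$. Then $D=O_\gamma(\log^2N)$, and Lemma~\ref{lem:sampling} gives the lower bound for all large $b$. The test $h_j(X_a)=v$ depends on $kb$ bits and has $q^{k-1}$ satisfying assignments. So each output bit is a DNF with $nq^{k-1}$ terms of width $kb$.
\end{proof}

For partial match, the hash functions are projections onto the sets of a design, in the sense of Nisan and Wigderson~\cite{NW94}.

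\begin{proof}[Proof of Theorem~\ref{thm:pm}]
We may assume $r\le n$. The number $s$ of cells then satisfies $s\le nd+n\le n^3$, and we may assume $t\le s$. Fix a constant $k\ge2$, and set
\[
b=\lceil\log n\rceil+12,\qquad q=2^b,\qquad D=\lceil10^5k^2d\Lambda\rceil=n^{o(1)} .
\]
Choose $b$ disjoint blocks of $m=\lfloor d/b\rfloor=\omega(1)$ coordinates each. Form sets $I_1,\dots,I_D$ independently, each by picking one uniform coordinate from every block. The size of the intersection of two sets is binomial with mean $b/m$. By the Chernoff bound, it is at least
\[
\nu=\lceil6b/m+2\log D\rceil=o(\log n)
\]
with probability at most $2^{-\nu}\le D^{-2}$. So we can fix the sets with all pairwise intersections smaller than $\nu$.

Let $h_j(p)$ be the restriction of $p$ to $I_j$. Any $k$ of the sets cover at least $kb-k^2\nu$ coordinates. Hence this is a $(k,\Gamma)$-family with $\Gamma=2^{k^2\nu}=n^{o(1)}$. Each query $(j,v)$ is a partial match query, so the query algorithm defines a forest $f$ of depth $t$.

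Let $X$ be a uniform list of $n$ distinct points, and let $M$ be the memory that stores them. Then $f(M)=\Occ(X)$. Since $2^d\ge n^2$, independent uniform points are distinct with probability at least $1/2$, so $\dfc(X)\le1$. Patterns without a $*$ recover the stored set from $M$, so $\dfc(M)\le r$. Theorem~\ref{thm:main} now gives
\[
(r+1)\,t\ge n^{1-6/(k-1)-o(1)} .
\]
This holds for every constant $k$, which proves the theorem.
\end{proof}

\appendix
\section{Reducing the number of cells of a sampler}\label{sec:hash}

\begin{lemma}\label{lem:hash}
Let $f$ be a forest with $N$ outputs and depth $t\le N$, and let $\cD$ be a distribution on $\{0,1\}^N$. There is a forest $f'$ of depth $t$ on $N^4$ cells of the same word size such that
\[
1-\Delta(f'(U),\cD)\ge\tfrac12\bigl(1-\Delta(f(U),\cD)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a uniformly random function from the addresses used by $f$ to $[N^4]$. Let $f^\chi$ simulate $f$, answering a probe to $c$ with the contents of cell $\chi(c)$. Write $\mu$ and $\mu_\chi$ for the output laws of $f$ and $f^\chi$.

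A \emph{full transcript} $\tau$ records the cells probed, and their contents, when all the trees of $f$ are run in order. It involves $|\tau|\le N^2$ cells and occurs with probability $W^{-|\tau|}$. The function $\chi$ is injective on these cells with probability at least $1/2$. When it is, the simulation also follows $\tau$ with probability $W^{-|\tau|}$.

Let $m_\chi(y)$ be the sum of $W^{-|\tau|}$ over the full transcripts with output $y$ on which $\chi$ is injective. Then $m_\chi(y)\le\min\{\mu(y),\mu_\chi(y)\}$ and $\E_\chi m_\chi(y)\ge\mu(y)/2$. For every $y$ with $\mu(y)>0$,
\[
\min\{\mu_\chi(y),\cD(y)\}\ge\frac{m_\chi(y)}{\mu(y)}\min\{\mu(y),\cD(y)\}.
\]
Summing over $y$ and averaging over $\chi$ shows that some $f^\chi$ satisfies the lemma.
\end{proof}

\end{document}
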